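\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{Df}{Definition}
\newtheorem{theorem}[Df]{Theorem}
\newtheorem{proposition}[Df]{Proposition}
\newtheorem{lemma}[Df]{Lemma}
\newtheorem{corollary}[Df]{Corollary}
\numberwithin{Df}{subsection}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Uq}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Proj}{\mathcal{P}roj}
\newcommand{\mt}{\operatorname{\mathsf{t}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\slt}{\mathfrak{sl}_{2}}
\newcommand{\kas}[1]{\langle #1\rangle}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title[A volume bound for Kashaev's invariant]{Trace functions and a volume bound for Kashaev's invariant}
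\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponential growth rate of Kashaev's invariant of any link is at most a universal constant times the simplicial volume of its complement. Up to the value of the constant, this is the upper bound predicted by the volume conjecture. The estimate holds at all roots of unity: apart from a polynomial factor, the invariant of a link is bounded by a power of the invariant of the figure-eight knot, with exponent proportional to the volume. The main tool is the modified trace on projective modules for quantum $\slt$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} A ribbon category assigns an invariant to every link colored by its objects. The invariant vanishes as soon as one color is a simple object of dimension zero. If that object is ambidextrous, one obtains a useful invariant by cutting the link open \cite{GPT}. Geer, Kujawa, and Patureau-Mirand showed that a simple projective object of a unimodular category is always ambidextrous, and that it gives rise to a trace on all projective objects \cite{GKP}.

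The example behind much of this theory is the $N$-dimensional Steinberg module for quantum $\slt$. It defines a link invariant $\kas{L}_{\zeta}$ for each root of unity $\zeta$ of order $N$, namely the value at $\zeta$ of the $N$th colored Jones polynomial, normalized to be $1$ on the unknot. For $\zeta=e^{2\pi i/N}$ this is Kashaev's quantum dilogarithm invariant $\kas{L}_{N}$ \cite{MM}. Write $\Vol(L)$ for the sum of the volumes of the hyperbolic pieces of $S^{3}\setminus L$. The volume conjecture \cite{Ka, MM} asserts that
\[
\lim_{N\to\infty}\frac{2\pi}{N}\log|\kas{L}_{N}|=\Vol(L)
\]
for every knot and every hyperbolic link.

The conjecture has been verified for particular knots and families, among them the figure-eight knot $4_{1}$, the torus knots \cite{KT}, and some hyperbolic knots with few crossings, beginning with $5_{2}$ \cite{Oh}. See \cite{MY} for a survey. Van der Veen showed that the growth is at most polynomial when the volume is zero \cite{Ve}. For an arbitrary knot, Garoufalidis and L\^e bounded the growth rate linearly in the crossing number \cite{GL}. However, knots of bounded volume can have arbitrarily many crossings, and to our knowledge no bound by any function of the volume has been available.

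For the Turaev--Viro invariants such a bound was found by Detcherry and Kalfagianni \cite{DK}. Their proof takes place in a semisimple topological field theory, in which the Steinberg module has been discarded. It therefore does not apply to Kashaev's invariant.

The main result of this paper is that there is a universal constant $C$ such that
\begin{equation}\label{E:Intro}
|\kas{L}_{\zeta}|\le N^{b}\,\kas{4_{1}}_{\zeta}^{\,C\Vol(L)}
\end{equation}
for every link $L$ and every root of unity $\zeta$ of order $N\ge 2$. Here $b$ depends only on $L$. In particular, with $C'=C\Vol(4_{1})$,
\[
\limsup_{N\to\infty}\frac{2\pi}{N}\log|\kas{L}_{N}|\le C'\,\Vol(L).
\]
The same constant bounds the growth rates which appear in Zagier's quantum modularity conjecture \cite{Za}. We do not obtain the conjectured value $C'=1$, and we prove no lower bound.

As in \cite{DK}, we use a theorem of J{\o}rgensen and Thurston to cut the link complement along tori into solid tori, products of a pair of pants with a circle, and pieces with few tetrahedra. Each torus bounds a knot exterior, and the Hennings construction \cite{He, KaR} attaches to this exterior a central element of the quantum group. Such elements were studied under the name of logarithmic invariants in \cite{MN, Mu, BBGe}. We use the trace on projective modules to define a norm on the center. In this norm the first two kinds of pieces cost only a power of $N$, and so does each element of the modular group (whose action on the center goes back to \cite{Ke, FGST}).

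For the triangulated pieces we need an exponent which is linear in the number of tetrahedra. The general bounds of \cite{CT} on surgery presentations are not linear, so we first take the connected sum of the manifold with its mirror image. This is the idea of Roberts' chain mail \cite{Ro}. It also underlies the comparisons of nonsemisimple invariants in \cite{CC, BCG}.

\section{Traces and Link Invariants for Quantum $\slt$}

\subsection{The quantum group}\label{SS:Uq}
Fix a root of unity $\zeta\in\C$ of order $N\ge2$. Choose a primitive $4N$th root of unity $\xi$ with $\xi^{4}=\zeta$ and set $q=\xi^{2}$. We write $\{n\}=q^{n}-q^{-n}$ and $[n]=\{n\}/\{1\}$, and use the corresponding factorials and binomial coefficients.

Let $\Uq$ be the Hopf algebra generated by a group-like element $k$ and elements $E$, $F$, where, with $K=k^{2}$,
\begin{gather*}
k^{4N}=1,\qquad E^{N}=F^{N}=0,\qquad kE=qEk,\qquad kF=q^{-1}Fk,\\
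EF-FE=\frac{K-K^{-1}}{\{1\}},\qquad
\Delta(E)=1\otimes E+E\otimes K,\qquad \Delta(F)=K^{-1}\otimes F+F\otimes 1 .
\end{gather*}
We denote its antipode by $S$ and its center by $\Zc$. For $m\in\Z/4N$ let $\pi_{m}\in\C[k]$ be the primitive idempotent with $k\pi_{m}=\xi^{m}\pi_{m}$. Put $E^{(a)}=E^{a}/[a]!$ and $F^{(a)}=F^{a}/[a]!$. We call
\[
F^{(b)}\pi_{m}E^{(a)}\qquad (0\le a,b<N,\ m\in\Z/4N)
\]
the \emph{standard basis} of $\Uq$.

The Hopf algebra $\Uq$ is unimodular and ribbon, with pivotal element $g=K^{1-N}$ and
\begin{equation}\label{E:R}
R=\sum_{m,m'\in\Z/4N}\ \sum_{n=0}^{N-1}\xi^{mm'}q^{n(n-1)/2}\{n\}!\ \pi_{m}E^{(n)}\otimes\pi_{m'}F^{(n)}
\end{equation}
(see \cite{RT, MN, BBGe}). Let $\theta\in\Zc$ be the element which acts as the twist. The facts about $\Uq$ and its modules which we quote are usually stated for $q=e^{\pi i/N}$. They follow for the other choices by Galois conjugation.

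The formulas
\[
\psi(k)=k^{-1},\qquad\psi(E)=K^{-1}E,\qquad\psi(F)=FK
\]
define an antilinear algebra automorphism $\psi$ of order two. It multiplies each standard basis element by a root of unity, and it fixes those with $a=b$. Conjugation by $\sum\xi^{mm'}\pi_{m}\otimes\pi_{m'}$ sends $E\otimes F$ to $K^{-1}E\otimes FK$. Together with the usual formula for the inverse of a $q$-exponential, this gives
\begin{equation}\label{E:psi}
(\psi\otimes\psi)(R)=R^{-1},\qquad \psi(g)=g^{-1}.
\end{equation}

\subsection{Modules}\label{SS:Modules}
We recall the representation theory of $\Uq$ (see \cite{RT, FGST}, or \cite{CGP} with the weights read modulo $4N$). A vector has weight $m$ if $k$ acts on it by $\xi^{m}$. For $0\le j<N$ let $V_{j}$ be the simple module of highest weight $j$. It is self-dual of dimension $j+1$, and
\[
V_{1}\otimes V_{j}\cong V_{j+1}\oplus V_{j-1}\qquad (1\le j\le N-2).
\]
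For $i\in\Z/4$ let $\sigma_{i}$ be the one-dimensional module of weight $iN$. The simple modules are the $4N$ modules $V_{j}\otimes\sigma_{i}$, and the projective ones among them are those with $j=N-1$. We write $\St=V_{N-1}$ for the Steinberg module.

Let $P_{V}$ denote the projective cover of a simple module $V$. If $V=V_{j}\otimes\sigma_{i}$ with $j<N-1$, then $P_{V}$ has Loewy layers
\begin{equation}\label{E:Loewy}
V,\qquad V_{N-2-j}\otimes(\sigma_{i+1}\oplus\sigma_{i-1}),\qquad V.
\end{equation}
Thus $\End(P_{V})$ is spanned by the identity and by a map of square zero which kills the radical of $P_{V}$. With the convention $V_{-1}=V_{-2}=0$ we have
\begin{equation}\label{E:Fusion}
\St\otimes V_{n}\cong P_{V_{N-1-n}}\oplus(\St\otimes V_{n-2})\qquad(0\le n<N).
\end{equation}

An element $z\in\Zc$ acts on a simple module $V$ by a scalar $\omega_{V}(z)$. If $V$ has highest weight $m$, this scalar is the coefficient of $\pi_{m}$ in the standard expansion of $z$. In particular, $\omega_{V}(\psi z)=\overline{\omega_{V}(z)}$.

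Put $y_{V}=q^{m+1-N}$. Then $V$ is projective exactly when $y_{V}=\pm1$. For $0<s<N$ there are four simple modules with $y_{V}=q^{\pm s}$. This set of four is closed under duality, and by \eqref{E:Loewy} its members have a common central character, which we denote by $\omega_{s}$. Consequently
\begin{equation}\label{E:Dual}
\omega_{V}=\omega_{V^{*}}\quad\text{if $V$ is not projective or if $V=\St$.}
\end{equation}

\subsection{Traces}\label{SS:Traces}
Since $\Uq$ is unimodular, \cite[Corollary 3.2.1]{GKP} shows that $\St$ is ambidextrous and that the ideal $\Proj$ of projective modules carries a nonzero trace $\mt$, unique up to a scalar. Thus the linear maps $\mt_{P}:\End(P)\to\C$ are cyclic, and $\mt_{P\otimes U}(f)$ is $\mt_{P}$ applied to the partial quantum trace of $f$ over $U$.

Call a linear form $\varphi$ on $\Uq$ \emph{symmetric} if $\varphi(xy)=\varphi(yx)$. By \cite{BBGa} the trace $\mt$ corresponds to the symmetric form $\mu(x)=\lambda(gx)$, where $\lambda$ is a right integral on $\Uq$. In particular,
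\begin{equation}\label{E:tmu}
\mt_{\Uq e}(z)=\mu(ze)
\end{equation}
for every idempotent $e$ and every $z\in\Zc$. The form $\mu$ takes a common value $\kappa$ on the elements $F^{(N-1)}\pi_{m}E^{(N-1)}$ and vanishes on the rest of the standard basis. We normalize $\mu$ and $\mt$ by taking
\[
\kappa=(8N^{3})^{-1/2}.
\]

The element $e=F^{(N-1)}\pi_{N-1}E^{(N-1)}$ is an idempotent with $\Uq e\cong\St$. Therefore
\begin{equation}\label{E:tSt}
\mt_{\St}(z)=\kappa\,\omega_{\St}(z),\qquad |\mt_{\St\otimes\sigma_{i}}(z)|=\kappa\,|\omega_{\St\otimes\sigma_{i}}(z)|.
\end{equation}
The multiplicity of $P_{V}$ in $\Uq\pi_{m}$ is $\dim\pi_{m}V$. Hence \eqref{E:tmu} also gives
\begin{equation}\label{E:muK}
\mu(zK^{n})=\sum_{V}\mt_{P_{V}}(z)\tr_{V}(K^{n})\qquad(z\in\Zc,\ n\in\Z),
\end{equation}
where $V$ runs over the simple modules and $\tr_{V}$ is the ordinary character.

\subsection{The universal invariant}\label{SS:Universal}
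Consider a framed oriented tangle with one open strand, and label each of its closed components by a symmetric form. Draw the tangle so that both strands point upward at every crossing. At each positive (resp.\ negative) crossing, put the first leg of $R$ (resp.\ $R^{-1}$) on the overstrand and the second leg on the understrand. On each arc between crossings put the power of $g$ prescribed by its rotation number. We refer to these elements as \emph{beads}.

Multiply the beads along each component and apply the labels to the closed components. The result lies in $\Zc$ and is an isotopy invariant, which we call the \emph{value} of the tangle. It has the following properties (see \cite{He, KaR, Ha}).
\begin{enumerate}
\item[(U1)] If all labels are characters, the value acts on a module $V$ as the Reshetikhin--Turaev invariant with the open strand colored by $V$. For arbitrary labels it is computed by the same rules, provided that we color every strand by the regular module and insert the linear map $x\mapsto\varphi(x)1$ at one point of each component labelled $\varphi$.
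\item[(U2)] Tying a tangle of value $z$ into a strand puts the bead $z$ on that strand. On a closed component this changes the label $\varphi$ to $z\varphi:=\varphi(z\,\cdot\,)$.
\item[(U3)] Replacing the open strand by parallel copies applies the iterated coproduct to the value. Reversing the open strand applies $S$.
\item[(U4)] If a tangle has value $z$, then its mirror image, with each label $\varphi$ replaced by $\bar\varphi(x)=\overline{\varphi(\psi x)}$, has value $\psi(z)$.
\item[(U5)] The value does not change when a component labelled $\mu$ is reversed, or when another strand is slid over such a component.
\end{enumerate}
Property (U4) follows from \eqref{E:psi} by reflecting the diagram in a vertical line. Note that $\bar\mu=\mu$.

A straight strand encircled by a positively linked, $0$-framed meridian labelled $\varphi$ has value
\begin{equation}\label{E:D}
D(\varphi)=\bigl(\mathrm{Id}\otimes\varphi(g\,\cdot\,)\bigr)(R_{21}R).
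\end{equation}
For a module $U$ and $z\in\Zc$ we set
\[
\Omega_{U}=D(\tr_{U}),\qquad \Phi(z)=D(z\mu).
\]
The assignment $U\mapsto\Omega_{U}$ takes direct sums to sums and tensor products to products.

\begin{lemma}\label{L:D}
Let $\varphi$ be a symmetric form, let $V$ be a simple module of highest weight $m$, and let $U$ be any module. Then
\[
\omega_{V}(D(\varphi))=\varphi(K^{m+1-N}),\qquad
\mt_{\St\otimes U}(D(\varphi))=\kappa\,\omega_{\St}(D(\Omega_{U}\varphi))=\kappa\,\varphi(\Omega_{U}).
\]
\end{lemma}

\begin{proof}
Apply the first leg of $R_{21}R$ to a highest weight vector $v$ and take the coefficient of $v$. Only the terms with $n=0$ in \eqref{E:R} contribute, and they leave $K^{m}$ in the second leg. This proves the first formula.

By (U3), $D(\varphi)$ acts on $\St\otimes U$ as a circle labelled $\varphi$ around two strands. Closing the strand $U$ turns it into a meridian of this circle, so the partial trace is $D(\Omega_{U}\varphi)$ by (U2). Now use \eqref{E:tSt} and the first formula with $m=N-1$.
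\end{proof}

\subsection{Links in $3$-manifolds}\label{SS:Manifolds}
All $3$-manifolds are compact, connected, and oriented. The following computation explains our choice of $\kappa$.

\begin{lemma}\label{L:Gauss}
A split unknot with framing $\pm1$ and label $\mu$ multiplies the value of a tangle by a scalar of modulus one.
\end{lemma}

\begin{proof}
Write $R=\sum r\otimes r'$ and let $u=\sum S(r')r$. For one of the two framings the scalar is $\mu(K^{n}u)$ for some $n\in\Z$. For the other it is the complex conjugate, by (U4). Only the top terms of \eqref{E:R} with $m'=-m$ contribute to $\mu(K^{n}u)$. Thus, for some integer $n'$,
\[
|\mu(K^{n}u)|=\kappa\,\bigl|\{N-1\}!\bigr|\,\Bigl|\sum_{m\in\Z/4N}\xi^{-m^{2}+2n'm}\Bigr|=\kappa\, N\sqrt{8N}=1.\qedhere
\]
\end{proof}

Let $Y$ be a closed $3$-manifold containing a framed oriented link $J=J_{0}\cup\dots\cup J_{r}$, and label $J_{1},\dots,J_{r}$ by symmetric forms $\varphi_{1},\dots,\varphi_{r}$. Present $Y$ by surgery on a link in $S^{3}$, label the surgery components by $\mu$, and cut $J_{0}$ open. We denote the value of the resulting tangle by
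\[
z(Y,J;\varphi_{1},\dots,\varphi_{r})\in\Zc.
\]
Two presentations of $(Y,J)$ are related by isotopies, by slides over surgery components, and by adding or removing split $\pm1$-framed unknots (see \cite{RT}). Hence, by (U5) and Lemma~\ref{L:Gauss}, this element is well defined up to a scalar of modulus one. We write $\doteq$ for equality up to such a scalar. By (U2) the invariant is multiplicative under connected sum along the distinguished components.

For a link $L$ in $S^{3}$, property (U1) and \cite{MM} give
\begin{equation}\label{E:Kashaev}
\kas{L}_{\zeta}\doteq\omega_{\St}\bigl(z(S^{3},L;\tr_{\St},\dots,\tr_{\St})\bigr).
\end{equation}

\section{Main Theorem}

\subsection{Two norms}\label{SS:Norms}
In this section $c$ denotes a positive absolute constant, which may change from one occurrence to the next. The constants implicit in $O(\,\cdot\,)$ are also absolute.

Put $(\zeta)_{n}=(1-\zeta)(1-\zeta^{2})\cdots(1-\zeta^{n})$ and
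\[
M=\max_{0\le n<N}|(\zeta)_{n}|.
\]
We have $|(\zeta)_{n}|=|\{n\}!|$ and $|(\zeta)_{n}(\zeta)_{N-1-n}|=N$ for $0\le n<N$. It follows that $M\ge N\ge2$ and that $|(\zeta)_{n}|^{-1}\le M$. Moreover, by the well-known formula for the figure-eight knot \cite{Ka, Za},
\begin{equation}\label{E:Eight}
M^{2}\le\sum_{n=0}^{N-1}|(\zeta)_{n}|^{2}=\kas{4_{1}}_{\zeta}.
\end{equation}

For $x$ in $\Uq$ or in a tensor power of $\Uq$, let $|x|$ be the sum of the absolute values of its coefficients in the standard basis. For a linear form $\varphi$, let $|\varphi|$ be the largest absolute value which it takes on the standard basis. Multiplication by $k$ on either side preserves $|x|$. Also $|\bar\varphi|=|\varphi|$ and $|\mu|\le1$.

\begin{lemma}\label{L:Exp}
For $x,y\in\Uq$ and any simple module $V$,
\[
|xy|\le M^{c}|x||y|,\qquad |\Delta(x)|,\ |S(x)|\le M^{c}|x|,\qquad |1|,\ |R^{\pm1}|,\ |\tr_{V}|\le M^{c}.
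\]
\end{lemma}

\begin{proof}
Let $n\in\Z$ and $0\le j<N$. Since $|\{n\}|=|1-\zeta^{n}|$, the product $\{n\}\{n-1\}\cdots\{n-j+1\}$ is either zero or has the modulus of $(\zeta)_{n'}/(\zeta)_{n'-j}$, where $n'$ is the residue of $n$ modulo $N$. Hence $\bigl|\qb{n}{j}\bigr|\le M^{3}$.

The multiplication of $\Uq$ is given by
\begin{gather*}
E^{(a)}E^{(b)}=\qb{a+b}{a}E^{(a+b)},\qquad F^{(a)}F^{(b)}=\qb{a+b}{a}F^{(a+b)},\\
E^{(a)}F^{(b)}\pi_{m}=\sum_{j}\qb{m+a-b}{j}F^{(b-j)}E^{(a-j)}\pi_{m},
\end{gather*}
where the first two products vanish if $a+b\ge N$. This proves the first inequality.

The coproduct of a divided power is a sum of at most $N$ tensor products of divided powers and powers of $K$, with coefficients of modulus one. The antipode multiplies a divided power by a power of $K$ and a scalar of modulus one. Also $\Delta(\pi_{m})=\sum_{i}\pi_{i}\otimes\pi_{m-i}$ and $S(\pi_{m})=\pi_{-m}$. This gives the bounds for $\Delta$ and $S$.

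We have $|1|=4N$, and the bound for $R^{\pm1}$ follows from \eqref{E:R} and \eqref{E:psi}. Finally, if $v\in V$ is a highest weight vector, the divided powers act on the basis $F^{(n)}v$ by binomial coefficients. This bounds $|\tr_{V}|$.
\end{proof}

Lemma~\ref{L:Exp} allows a loss of $M^{c}$ at every step. We can afford this only for a number of steps proportional to the volume. For all other steps we use a second norm, defined on the center by means of the trace:
\[
\|z\|=\max_{V\text{ simple}}\ \max\bigl(|\omega_{V}(z)|,\ |\mt_{P_{V}}(z)|\bigr).
\]
Tensoring \eqref{E:Fusion} with $\sigma_{i}$ shows that, for every simple module $V$,
\begin{equation}\label{E:StU}
|\mt_{P_{V}}(z)|\le2\max_{U\text{ simple}}|\mt_{\St\otimes U}(z)|.
\end{equation}

\begin{lemma}\label{L:Poly}
For $z,z'\in\Zc$ and any simple module $V$,
\[
\|1\|,\ \|\Omega_{V}\|,\ \|\theta^{\pm1}\|\le N^{c},\qquad
\|zz'\|\le N^{c}\|z\|\|z'\|,\qquad \|\Phi(z)\|\le N^{c}\|z\|.
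\]
\end{lemma}

\begin{proof}
Let $U$ be simple. By Lemma~\ref{L:D}, $\omega_{U}(\Omega_{V})$ is a sum of at most $N$ roots of unity, and
\[
|\mt_{\St\otimes U}(\Omega_{V})|=\kappa\,|\tr_{V}(\Omega_{U})|\le N^{2}.
\]
With \eqref{E:StU} this bounds $\|\Omega_{V}\|$, and in particular the norm of $1=\Omega_{V_{0}}$.

The twist acts on simple modules by roots of unity. On $\St\otimes U$ it therefore agrees with the double braiding up to a root of unity. The partial trace of the double braiding is $\omega_{\St}(\Omega_{U})$, and by (U4) that of its inverse is the complex conjugate. Hence $|\mt_{\St\otimes U}(\theta^{\pm1})|\le N$, which bounds $\|\theta^{\pm1}\|$.

The radical of $\End(P_{V})$ has square zero. Thus $(z-\omega_{V}(z))(z'-\omega_{V}(z'))$ acts by zero on $P_{V}$, and
\[
\mt_{P_{V}}(zz')=\omega_{V}(z)\mt_{P_{V}}(z')+\omega_{V}(z')\mt_{P_{V}}(z)-\omega_{V}(z)\omega_{V}(z')\mt_{P_{V}}(1).
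\]
Since $\omega_{V}$ is multiplicative, this bounds $\|zz'\|$.

By \eqref{E:muK} we have $|\mu(zK^{n})|\le4N^{2}\|z\|$ for all $z\in\Zc$ and $n\in\Z$. Lemma~\ref{L:D} now gives
\[
|\omega_{V}(\Phi(z))|\le4N^{2}\|z\|,\qquad
|\mt_{\St\otimes U}(\Phi(z))|=\kappa\,|\mu(z\Omega_{U})|\le4N^{2}\|z\Omega_{U}\|.
\]
The bound for $\Phi$ follows from \eqref{E:StU} and the inequalities already proved.
\end{proof}

The next lemma lets us pass from the second norm to the first.

\begin{lemma}\label{L:Compare}
For all $z\in\Zc$ we have $|z\mu|\le M^{c}\|z\|$.
\end{lemma}

\begin{proof}
We begin by bounding the idempotents of the nonsemisimple blocks. Let $\Omega=\Omega_{V_{1}}$. By Lemma~\ref{L:D} it acts on a simple module $V$ by $y_{V}+y_{V}^{-1}$. Let $\tau_{n}$ be the polynomial with $\tau_{n}(y+y^{-1})=y^{n}+y^{-n}$. Then
\[
\tau_{n}(\Omega)=\Omega_{V_{n}}-\Omega_{V_{n-2}}\qquad(0<n<N),
\]
and $|\Omega_{V_{n}}|\le M^{c}$ by \eqref{E:D} and Lemma~\ref{L:Exp}. Applying the identity $\tau_{a+b}=\tau_{a}\tau_{b}-\tau_{a-b}$ a bounded number of times, we obtain $|\tau_{n}(\Omega)|\le M^{c}$ for all $|n|<2N$.

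Consider the Fej\'er kernel
\[
f(y)=\sum_{|n|<2N}w_{n}y^{n}=\frac{(1-y^{2N})(1-y^{-2N})}{4N^{2}(1-y)(1-y^{-1})},\qquad w_{n}=\frac{2N-|n|}{4N^{2}}.
\]
It satisfies $f(1)=1$ and vanishes at the other $2N$th roots of unity. Its derivative vanishes at all $2N$th roots of unity. For $0<s<N$ put
\[
p_{s}=\sum_{|n|<2N}w_{n}q^{ns}\tau_{n},\qquad e_{s}=p_{s}(\Omega).
\]
Then $p_{s}(y+y^{-1})=f(yq^{s})+f(yq^{-s})$. Hence the value of $p_{s}$ at $y_{V}+y_{V}^{-1}$ is $1$ if $y_{V}=q^{\pm s}$ and $0$ otherwise. If $V$ is not projective, then $y_{V}\ne\pm1$, and so the derivative of $p_{s}$ vanishes at this point. It follows that $e_{s}$ acts on $P_{V}$ as the identity if $y_{V}=q^{\pm s}$, and as zero otherwise. Since $\sum w_{n}=1$, we have $|e_{s}|\le M^{c}$, and therefore $|e_{s}\mu|\le M^{c}$.

Now let $z'=z-\sum_{s}\omega_{s}(z)e_{s}$. This element acts nilpotently on each indecomposable projective module which is not simple. It therefore kills the radical of every $P_{V}$, and hence the radical of $\Uq$. Thus $z'\mu$ is a symmetric form on the semisimple quotient of $\Uq$, that is, a linear combination of characters. Evaluating on primitive idempotents and using \eqref{E:tmu}, we find
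\[
z\mu=\sum_{s}\omega_{s}(z)\,e_{s}\mu+\sum_{V}\mt_{P_{V}}(z')\tr_{V}.
\]
Here $|\mt_{P_{V}}(z')|\le(1+\|1\|)\|z\|$, and there are fewer than $5N$ terms. The result follows from Lemmas~\ref{L:Exp} and~\ref{L:Poly}.
\end{proof}

\subsection{Cutting along tori}\label{SS:Tori}
By an \emph{exterior} we mean a $3$-manifold $W$ whose boundary is a torus, together with a framed oriented link in its interior, possibly empty, labelled by characters of simple modules. A \emph{marking} of $W$ presents it as the exterior of a framed oriented knot $J_{0}$ in a closed manifold. A marking is determined by the meridian and longitude $(\alpha,\beta)$ of $J_{0}$ on $\partial W$, and any two markings differ by an element of $SL_{2}(\Z)$. Section~\ref{SS:Manifolds} attaches to a marked exterior an element $z(W)\in\Zc$, obtained by cutting $J_{0}$ open.

\begin{lemma}\label{L:Marking}
Let $z$ be the invariant of a marked exterior $W$. Then $\Phi(z)$ is the invariant of $W$ for another marking. If $z'$ is the invariant for any other marking, then $\|z'\|\le N^{b}\|z\|$, where $b$ depends only on the matrix relating the two markings.
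\end{lemma}

\begin{proof}
Perform surgery on $J_{0}$, and take a positively linked, $0$-framed meridian of $J_{0}$ as the new distinguished knot. By (U2) the invariant becomes $\Phi(z)$. The new knot is isotopic to the core of the surgery torus, so its exterior is again $W$. Its marking is $\pm(\beta,-\alpha)$.

Changing the framing of $J_{0}$ replaces $(\alpha,\beta)$ by $(\alpha,\beta\pm\alpha)$ and $z$ by $\theta^{\pm1}z$. These three operations generate $SL_{2}(\Z)$ as a monoid, so the inequality follows from Lemma~\ref{L:Poly}.
\end{proof}

\begin{lemma}\label{L:Glue}
Let $Q$ be a $3$-manifold with boundary tori $T_{0},\dots,T_{r}$, and let $W$ be obtained by gluing an exterior $W_{i}$ to $T_{i}$ for each $i\ge1$. Suppose that $Q$ is the exterior of a framed oriented link $J=J_{0}\cup\dots\cup J_{r}$ in a closed manifold $Y$, with $T_{i}$ surrounding $J_{i}$. Then there are markings of $W$ and of the $W_{i}$, independent of $\zeta$, for which
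\[
z(W)\doteq z\bigl(Y,J;\,z(W_{1})\mu,\dots,z(W_{r})\mu\bigr).
\]
\end{lemma}

\begin{proof}
Mark $W$ by the meridian and longitude of $J_{0}$. For $i\ge1$, fill $W_{i}$ along the meridian of $J_{i}$. This gives a closed manifold $Y_{i}$ with a core $J_{i}'$, which we frame by the longitude of $J_{i}$.

The exterior of $J_{i}\#J_{i}'$ in $Y\#Y_{i}$ consists of the exteriors of the two summands and a copy of $\Sigma\times S^{1}$, where $\Sigma$ is a pair of pants and the circle fibers are meridians. Surgery on $J_{i}\#J_{i}'$ with the sum of the framings caps off one boundary circle of $\Sigma$. It therefore glues the two exteriors together, matching the meridian slopes and the longitude slopes. Up to isotopy there are two orientation-reversing gluing maps with this property, and they correspond to the two orientations of $J_{i}'$. Choose the one which gives $W$.

Do this for every $i\ge1$. By (U2), the surgery component $J_{i}\#J_{i}'$ labelled $\mu$ may be replaced by $J_{i}$ labelled $z(W_{i})\mu$.
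\end{proof}

\subsection{Heegaard diagrams}\label{SS:Heegaard}
Let $J$ be a framed link in a closed manifold $Y$. A \emph{Heegaard diagram} of $(Y,J)$ consists of the following data:
\begin{enumerate}
\item a handlebody $H$ with one $0$-handle and $h$ one-handles;
\item disjoint curves on $\partial H$ along which $2$-handles are attached to give the complement $Y_{0}$ of an open ball in $Y$;
\item a diagram of $J$ on $\partial H$, where $J$ is pushed slightly into $H$ and has the framing given by the surface.
\end{enumerate}
We require all curves to run over the one-handles parallel to the cores and without crossings. The \emph{size} of the diagram is the sum of $h$, the number of curves, the number of crossings, and the number of passages of curves over one-handles. Here the curves include both the attaching curves and the components of $J$.

\begin{lemma}\label{L:Heegaard}
Let $Q$ be a $3$-manifold, bounded by tori, which has a triangulation with $t$ tetrahedra. Then $Q$ is the exterior of a framed link $J$ in a closed manifold $Y$ such that $(Y,J)$ has a Heegaard diagram of size $O(t)$.
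\end{lemma}

\begin{proof}
After two barycentric subdivisions, choose an essential simple closed edge path on each boundary torus. Attach the cone over this path, and then fill in the resulting sphere with a cone. We obtain a closed manifold $Y$ made of $O(t)$ tetrahedra. In each added solid torus, the two edges from the center of the ball to the center of the disc form a core. Let $J$ be the union of these cores.

Thicken the triangulation to a handle decomposition, and let $H$ be the neighborhood of the $1$-skeleton. Each attaching curve of a $2$-handle runs three times over a one-handle and has three arcs on the $0$-handles. Push $J$ to $\partial H$ so that it runs parallel to the attaching curves on the one-handles. On each $0$-handle which it visits, let it cross each attaching arc at most once. This gives $O(t)$ crossings and $O(t)$ passages. Frame $J$ by $\partial H$.

Finally, merge the $0$-handles along a spanning tree of the $1$-skeleton. Discard the $2$-handles which belong to a spanning tree of the dual graph, since together with the $3$-handles they form a ball.
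\end{proof}

\begin{proposition}\label{P:Linear}
Suppose that $(Y,J)$ has a Heegaard diagram of size $n$, and let $z=z(Y,J;\varphi_{1},\dots,\varphi_{r})$. If $V$ is a simple module with $\omega_{V}=\omega_{V^{*}}$, then
\[
|\omega_{V}(z)|\le M^{cn}\,|\varphi_{1}|\cdots|\varphi_{r}|.
\]
\end{proposition}

\begin{proof}
We first double the manifold. The double of $Y_{0}$ is $Y\#\overline{Y}$. It is obtained from the double $H\cup\overline{H}$ by surgery on the attaching curves, framed by $\partial H$. It contains $J\subset H$ and the mirror image $\overline{J}\subset\overline{H}$, and we label $\overline{J}_{i}$ by $\bar\varphi_{i}$.

Choose a point of the diagram of $J_{0}$ away from the crossings. This point lies on the sphere $\partial Y_{0}$. A small band through it, transverse to $\partial H$, therefore forms the connected sum of $J_{0}$ with the reverse of $\overline{J}_{0}$. Let $z'$ be the invariant of the resulting link in $Y\#\overline{Y}$, cut open along this component. By (U2), (U3), and (U4), $z'$ agrees with $z\,S(\psi z)$ up to a power of $\theta$ and a scalar of modulus one. Hence
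\begin{equation}\label{E:Square}
|\omega_{V}(z)|^{2}=|\omega_{V}(z)|\,|\omega_{V^{*}}(z)|=|\omega_{V}(z')|\le|z'|.
\end{equation}

Next we describe a diagram for $z'$. The manifold $H\cup\overline{H}$ is obtained from $S^{3}$, the double of the $0$-handle, by removing $h$ pairs of balls and identifying their boundaries in pairs. All of our curves lie near $\partial H$. Shift $\overline{J}$ slightly sideways and project to the boundary of the $0$-handle. This gives a diagram with $O(n)$ crossings and $O(n)$ endpoints on the balls, which we call the \emph{planar part}.

Now trade each pair of balls for a $0$-framed surgery circle (see \cite[Section 5.4]{GS}). The strands which ended on the two balls become joined by a ribbon of parallel strands, and the surgery circle encloses this ribbon. The $h$ ribbons contain $O(n)$ strands altogether. They may cross the planar part and each other many times, and we must show that these crossings cost nothing. By a planar isotopy we may assume that each ribbon runs upward at both of its ends, and that both strands point upward at each crossing of the planar part.

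Compute $z'$ as in (U1), inserting the labels on the planar part. By (U3), the circle around a ribbon acts on the tensor product of the colors of its strands as the central element $\Lambda=D(\mu)$. In \eqref{E:D} the form $\mu$ kills all terms of $R_{21}R$ except those of top degree in both factors, so
\[
\Lambda\in F^{N-1}\,\C[k]\,E^{N-1}.
\]
Being central, $\Lambda$ is annihilated on both sides by $E$ and $F$, and hence by $K-K^{-1}$. It follows that
\[
\Lambda=\sum_{i\in\Z/4}\Lambda_{i},\qquad \Lambda_{i}=\Lambda\pi_{iN}\in\Zc,
\]
and that the action of $\Lambda_{i}$ on any module factors through a direct sum of copies of $\sigma_{i}$. By Lemma~\ref{L:Exp} we have $|\Lambda_{i}|\le M^{c}$.

Expand $z'$ into $4^{h}$ terms by choosing one summand $\Lambda_{i}$ for each ribbon. In a given term, use naturality to slide the two halves of the factorization of $\Lambda_{i}$ to the two ends of the ribbon. The ribbon becomes a single strand, colored by $\sigma_{i}$ tensored with a vector space. Since $E$ and $F$ act by zero on $\sigma_{i}$, a crossing with this strand only puts a power of $k$ on the other strand. Its cups and caps contribute roots of unity. Contracting the vector space then reunites the two halves of the factorization.

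Thus, up to a root of unity, each term is obtained from the following beads:
\begin{enumerate}
\item a copy of $R^{\pm1}$ for each crossing of the planar part;
\item for each ribbon, an iterated coproduct of some $\Lambda_{i}$, with one leg on each strand and with $S$ applied to the legs on downward strands;
\item powers of $k$ between these beads.
\end{enumerate}
Powers of $k$ do not change the norm. The other beads have $O(n)$ legs in total, and there are $O(n)$ components. Each term is therefore computed from $O(n)$ tensors of norm at most $M^{c}$ by $O(n)$ coproducts, antipodes, and products, followed by the labels $\mu$, $\varphi_{i}$, and $\bar\varphi_{i}$. Lemma~\ref{L:Exp} gives
\[
|z'|\le4^{h}M^{cn}\,|\varphi_{1}|^{2}\cdots|\varphi_{r}|^{2},
\]
and the proposition follows from \eqref{E:Square}.
\end{proof}

\begin{corollary}\label{C:Piece}
Let $W=Q\cup W_{1}\cup\dots\cup W_{r}$ be as in Lemma~\ref{L:Glue}, and suppose that $Q$ has a triangulation with $t$ tetrahedra. Then there are markings of $W$ and of the $W_{i}$, independent of $\zeta$, for which
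\[
\|z(W)\|\le M^{ct}\,\|z(W_{1})\|\cdots\|z(W_{r})\|.
\]
\end{corollary}

\begin{proof}
Take $(Y,J)$ from Lemma~\ref{L:Heegaard}, and let $z=z(Y,J;z(W_{1})\mu,\dots,z(W_{r})\mu)$ be the invariant of $W$ given by Lemma~\ref{L:Glue}. By Lemma~\ref{L:Marking}, $\Phi(z)$ is the invariant of $W$ for another marking. We bound $\|\Phi(z)\|$.

Let $U$ be a simple module. The element $\Phi(z\Omega_{U})$ is the invariant of the link in $Y$ obtained by labelling $J_{0}$ with $\mu$ and adding two meridians of $J_{0}$, one labelled $\tr_{U}$ and one cut open. This link also has a Heegaard diagram of size $O(t)$. Since $r=O(t)$, Proposition~\ref{P:Linear} and Lemmas~\ref{L:Exp} and~\ref{L:Compare} give
\[
|\omega_{V}(\Phi(z\Omega_{U}))|\le M^{ct}\,\|z(W_{1})\|\cdots\|z(W_{r})\|
\]
for every $V$ as in \eqref{E:Dual}.

Taking $U=V_{0}$ bounds $\omega_{V}(\Phi(z))$ when $V$ is not projective. Taking $V=\St$ bounds $\mt_{\St\otimes U}(\Phi(z))$ for all simple $U$, by Lemma~\ref{L:D}. By \eqref{E:StU} and \eqref{E:tSt}, these numbers control the remaining terms in the definition of $\|\Phi(z)\|$, up to a factor $N^{c}\le M^{c}$.
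\end{proof}

\subsection{The volume bound}\label{SS:Main}
The geometric input is the following theorem of J{\o}rgensen and Thurston \cite[Section 5.11]{Th}. A detailed proof is given in \cite{KoR}.

\begin{theorem}\label{T:JT}
There is a constant $c_{0}$ with the following property. From any complete orientable hyperbolic $3$-manifold of finite volume $v$ one can remove neighborhoods of the cusps, and open tubular neighborhoods of finitely many disjoint simple closed geodesics, so that the remaining manifold has a triangulation with at most $c_{0}v$ tetrahedra.
\end{theorem}

We can now prove the main theorem. Recall that $\zeta$ is an arbitrary root of unity of order $N\ge2$, that $\|\cdot\|$ is the norm of Section~\ref{SS:Norms}, and that $\Vol(L)$ is the sum of the volumes of the hyperbolic pieces of $S^{3}\setminus L$. We give links in $S^{3}$ the zero framing.

\begin{theorem}\label{T:Main}
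There is an absolute constant $C$ with the following property. For every link $L=L_{0}\cup\dots\cup L_{r}$ in $S^{3}$ there is a number $b$ such that
\[
|\kas{L}_{\zeta}|\le N^{b}\,\kas{4_{1}}_{\zeta}^{\,C\Vol(L)}
\]
for all $\zeta$. If $L$ is not split, then more generally
\[
\bigl\|z(S^{3},L;\tr_{U_{1}},\dots,\tr_{U_{r}})\bigr\|\le N^{b}\,\kas{4_{1}}_{\zeta}^{\,C\Vol(L)}
\]
for all $\zeta$ and all simple modules $U_{1},\dots,U_{r}$.
\end{theorem}

\begin{proof}
If $L$ is split, then $\kas{L}_{\zeta}=0$ because $\St$ has quantum dimension zero. So assume that $L$ is not split. By \eqref{E:Kashaev} it is enough to prove the second inequality.

The exterior of $L$ is irreducible. By the torus decomposition and Thurston's hyperbolization theorem, it can be cut along tori into Seifert fibered pieces and hyperbolic pieces of total volume $\Vol(L)$. The sphere $S^{3}$ contains no Klein bottle and no nonseparating torus, so each Seifert piece has a planar base. Vertical tori cut such a piece into solid tori and copies of $\Sigma\times S^{1}$, where $\Sigma$ is a pair of pants. To each hyperbolic piece we apply Theorem~\ref{T:JT}.

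In this way the exterior of $L_{0}$ is cut, along finitely many disjoint tori, into pieces of four kinds:
\begin{enumerate}
\item solid tori disjoint from $L$;
\item tubular neighborhoods of $L_{1},\dots,L_{r}$;
\item copies of $\Sigma\times S^{1}$;
\item triangulated manifolds, with at most $c_{0}\Vol(L)$ tetrahedra in total.
\end{enumerate}

Let $T$ be one of these tori, or the boundary of the exterior of $L_{0}$. It separates $S^{3}$. Let $W_{T}$ be the side which does not contain $L_{0}$, together with the labelled components of $L$ lying in it. This is an exterior in the sense of Section~\ref{SS:Tori}. Let $t(W_{T})$ be the total number of tetrahedra in its pieces of the fourth kind, and let $c_{1}$ be the constant of Corollary~\ref{C:Piece}. We claim that for every marking of $W_{T}$ there is a number $b$, independent of $\zeta$ and of the $U_{i}$, such that
\begin{equation}\label{E:Claim}
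\|z(W_{T})\|\le N^{b}M^{c_{1}t(W_{T})}.
\end{equation}

By Lemma~\ref{L:Marking} it suffices to prove this for one marking. We use induction on the number of pieces in $W_{T}$. Write $W_{T}=Q\cup W_{1}\cup\dots\cup W_{p}$, where $Q$ is the piece adjacent to $T$. The claim holds for $W_{1},\dots,W_{p}$ with any markings.

If $Q$ is of the first kind, then $W_{T}$ is the exterior of an unknot in $S^{3}$, and $z(W_{T})\doteq1$. If $Q$ is of the second kind, then $W_{T}$ is the exterior of one component of a Hopf link, and $z(W_{T})\doteq\Omega_{U_{i}}$ for some $i$. In both cases \eqref{E:Claim} follows from Lemma~\ref{L:Poly}.

If $Q=\Sigma\times S^{1}$, mark $W_{1}$ and $W_{2}$ so that their meridians are circle fibers. For suitable orientations, $W_{T}$ is the exterior of the connected sum of the two corresponding knots. Hence $z(W_{T})\doteq z(W_{1})z(W_{2})$, and Lemma~\ref{L:Poly} applies again.

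If $Q$ is of the fourth kind, then \eqref{E:Claim} follows from Corollary~\ref{C:Piece}. This completes the induction.

Now take $W_{T}$ to be the whole exterior of $L_{0}$, with its standard marking. By \eqref{E:Claim} and \eqref{E:Eight}, the theorem holds with $C=c_{0}c_{1}/2$.
\end{proof}

\section{Applications}\label{S:Applications}

\subsection{} We now specialize Theorem~\ref{T:Main} to several choices of the root of unity, the link, and the colors. Throughout this section $C'=C\Vol(4_{1})$, and $\log0=-\infty$.

\subsection{The volume conjecture}
The figure-eight knot satisfies the volume conjecture (see \cite{MY}). Taking $\zeta=e^{2\pi i/N}$ in Theorem~\ref{T:Main}, we obtain the following.

\begin{theorem}\label{T:Volume}
For every link $L$ in $S^{3}$,
\[
\limsup_{N\to\infty}\frac{2\pi}{N}\log|\kas{L}_{N}|\le C'\,\Vol(L).
\]
\end{theorem}

The linear dependence on the volume cannot be improved. Indeed, the connected sum of $n$ figure-eight knots has volume $n\Vol(4_{1})$ and invariant $\kas{4_{1}}_{\zeta}^{\,n}$.

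\subsection{Quantum modularity}
Let $\gamma=\left(\begin{smallmatrix}a_{1}&a_{2}\\ a_{3}&a_{4}\end{smallmatrix}\right)\in SL_{2}(\Z)$ with $a_{3}\ne0$, and for large integers $n$ set
\[
\zeta_{n}=\exp\Bigl(2\pi i\,\frac{a_{1}n+a_{2}}{a_{3}n+a_{4}}\Bigr).
\]
Zagier's conjecture \cite{Za} predicts, for every hyperbolic knot $L$ and every $\gamma$, that $\frac{2\pi}{n}\log|\kas{L}_{\zeta_{n}}|$ tends to $\Vol(L)$. For the figure-eight knot this is a theorem \cite{GZ, BD}. Since the order of $\zeta_{n}$ grows linearly in $n$, Theorem~\ref{T:Main} gives a bound whose constant does not depend on $\gamma$.

\begin{theorem}\label{T:Modular}
For every link $L$ in $S^{3}$ and every $\gamma$ as above,
\[
\limsup_{n\to\infty}\frac{2\pi}{n}\log|\kas{L}_{\zeta_{n}}|\le C'\,\Vol(L).
\]
\end{theorem}

\subsection{Links of bounded volume}
Inserting full twists on a set of strands of a link produces Dehn fillings of one fixed link exterior, and Dehn filling does not increase the simplicial volume \cite{Th}. By Theorem~\ref{T:Volume}, the growth rate of Kashaev's invariant is therefore bounded on any family obtained by twisting a fixed link in finitely many places. The same is true of the family of all iterated cables of a fixed knot, since cabling does not change the volume. In such families the crossing number, and with it the bound of \cite{GL}, is generally unbounded.

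If $\Vol(L)=0$, then Theorem~\ref{T:Main} says that $|\kas{L}_{\zeta}|\le N^{b}$. This recovers the polynomial bound of \cite{Ve}, simultaneously for all Galois conjugates of Kashaev's invariant.

\subsection{Other colors}
For a knot, the central element in the second part of Theorem~\ref{T:Main} is the one from which Murakami and Nagatomo extract their logarithmic invariants \cite{MN}. The theorem bounds both its eigenvalues and its traces on the indecomposable projective modules.

For a link which is not split, the theorem also bounds the value at $\zeta$ of every colored Jones polynomial whose colors have dimension at most $N$. When $N$ is odd and $\zeta=e^{4\pi i/N}$, the Turaev--Viro invariant of the link complement is a sum of squared moduli of such values, up to an elementary factor \cite{DKY}. Since $M\le2^{N}$, Theorem~\ref{T:Main} thus contains, for these link complements, the linear bound of \cite{DK} on the growth of the Turaev--Viro invariants.

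\begin{thebibliography}{BBGa}

\bibitem[BBGa]{BBGa} A. Beliakova, C. Blanchet, and A. M. Gainutdinov, \emph{Modified trace is a symmetrised integral}, Selecta Math. (N.S.) \textbf{27} (2021).

\bibitem[BBGe]{BBGe} A. Beliakova, C. Blanchet, and N. Geer, \emph{Logarithmic Hennings invariants for restricted quantum $\mathfrak{sl}(2)$}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem[BD]{BD} S. Bettin and S. Drappeau, \emph{Modularity and value distribution of quantum invariants of hyperbolic knots}, Math. Ann. \textbf{382} (2022).

\bibitem[BCG]{BCG} N. Bridges, S. Cui, and N. Geer, \emph{Chromatic spherical and renormalized Reshetikhin--Turaev invariants for Drinfeld centers}, arXiv:2611.06708.

\bibitem[CC]{CC} L. Chang and S. X. Cui, \emph{On two invariants of three manifolds from Hopf algebras}, Adv. Math. \textbf{351} (2019).

\bibitem[CGP]{CGP} F. Costantino, N. Geer, and B. Patureau-Mirand, \emph{Some remarks on the unrolled quantum group of $\mathfrak{sl}(2)$}, J. Pure Appl. Algebra \textbf{219} (2015).

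\bibitem[CT]{CT} F. Costantino and D. Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. \textbf{1} (2008).

\bibitem[DK]{DK} R. Detcherry and E. Kalfagianni, \emph{Gromov norm and Turaev--Viro invariants of 3-manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020).

\bibitem[DKY]{DKY} R. Detcherry, E. Kalfagianni, and T. Yang, \emph{Turaev--Viro invariants, colored Jones polynomials, and volume}, Quantum Topol. \textbf{9} (2018).

\bibitem[FGST]{FGST} B. L. Feigin, A. M. Gainutdinov, A. M. Semikhatov, and I. Yu. Tipunin, \emph{Modular group representations and fusion in logarithmic conformal field theories and in the quantum group center}, Comm. Math. Phys. \textbf{265} (2006).

\bibitem[GL]{GL} S. Garoufalidis and T. T. Q. L\^e, \emph{Asymptotics of the colored Jones function of a knot}, Geom. Topol. \textbf{15} (2011).

\bibitem[GZ]{GZ} S. Garoufalidis and D. Zagier, \emph{Knots, perturbative series and quantum modularity}, SIGMA \textbf{20} (2024).

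\bibitem[GKP]{GKP} N. Geer, J. Kujawa, and B. Patureau-Mirand, \emph{Ambidextrous objects and trace functions for nonsemisimple categories}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem[GPT]{GPT} N. Geer, B. Patureau-Mirand, and V. Turaev, \emph{Modified quantum dimensions and re-normalized link invariants}, Compos. Math. \textbf{145} (2009).

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem[Ha]{Ha} K. Habiro, \emph{Bottom tangles and universal invariants}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[He]{He} M. Hennings, \emph{Invariants of links and 3-manifolds obtained from Hopf algebras}, J. London Math. Soc. (2) \textbf{54} (1996).

\bibitem[Ka]{Ka} R. M. Kashaev, \emph{The hyperbolic volume of knots from the quantum dilogarithm}, Lett. Math. Phys. \textbf{39} (1997).

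\bibitem[KT]{KT} R. M. Kashaev and O. Tirkkonen, \emph{A proof of the volume conjecture on torus knots}, Zap. Nauchn. Sem. POMI \textbf{269} (2000).

\bibitem[KaR]{KaR} L. H. Kauffman and D. E. Radford, \emph{Invariants of 3-manifolds derived from finite-dimensional Hopf algebras}, J. Knot Theory Ramifications \textbf{4} (1995).

\bibitem[Ke]{Ke} T. Kerler, \emph{Mapping class group actions on quantum doubles}, Comm. Math. Phys. \textbf{168} (1995).

\bibitem[KoR]{KoR} T. Kobayashi and Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. \textbf{560}, Amer. Math. Soc., 2011.

\bibitem[MM]{MM} H. Murakami and J. Murakami, \emph{The colored Jones polynomials and the simplicial volume of a knot}, Acta Math. \textbf{186} (2001).

\bibitem[MY]{MY} H. Murakami and Y. Yokota, \emph{Volume conjecture for knots}, SpringerBriefs in Mathematical Physics, Springer, 2018.

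\bibitem[Mu]{Mu} J. Murakami, \emph{Generalized Kashaev invariants for knots in three manifolds}, Quantum Topol. \textbf{8} (2017).

\bibitem[MN]{MN} J. Murakami and K. Nagatomo, \emph{Logarithmic knot invariants arising from restricted quantum groups}, Internat. J. Math. \textbf{19} (2008).

\bibitem[Oh]{Oh} T. Ohtsuki, \emph{On the asymptotic expansion of the Kashaev invariant of the $5_{2}$ knot}, Quantum Topol. \textbf{7} (2016).

\bibitem[RT]{RT} N. Reshetikhin and V. G. Turaev, \emph{Invariants of 3-manifolds via link polynomials and quantum groups}, Invent. Math. \textbf{103} (1991).

\bibitem[Ro]{Ro} J. Roberts, \emph{Skein theory and Turaev--Viro invariants}, Topology \textbf{34} (1995).

\bibitem[Th]{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem[Ve]{Ve} R. van der Veen, \emph{A cabling formula for the colored Jones polynomial}, arXiv:0807.2679.

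\bibitem[Za]{Za} D. Zagier, \emph{Quantum modular forms}, in Quanta of maths, Clay Math. Proc. \textbf{11}, Amer. Math. Soc., 2010.

\end{thebibliography}

\end{document}
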